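# Compressible Navier–Stokes flows with bounded density and critical velocity: existence, and uniqueness among finite-energy weak solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the barotropic compressible Navier–Stokes equations on $\mathbb T^3$, locally in time, for any bounded nonnegative density and any velocity in the critical space $B^{1/2}_{2,1}$. For every locally Lipschitz pressure, the solution is unique among finite-energy weak solutions with bounded density. For $P=a\rho^\gamma$ with $\gamma>3/2$, it is unique among all Lions–Feireisl weak solutions. As a consequence we prove the uniqueness conjecture of Danchin and Mucha in three dimensions.

## 1. Introduction

On the unit torus $\mathbb T^3$ consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=Lu, \tag{1}
$$
where $L=\mu\Delta+(\nu-\mu)\nabla\operatorname{div}$ and $\mu,\nu>0$. Throughout, $P$ is locally Lipschitz on $[0,\infty)$ and normalized by $P(0)=0$. It need not be monotone. To treat unbounded densities we also assume:

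**(P)** $sP'(s)$ is locally Lipschitz on $[0,\infty)$, and $C^{-1}s^\gamma-C\le P(s)\le C(1+s^\gamma)$ for some $\gamma>3/2$.

Put $e(s)=s\int_1^sP(\xi)\xi^{-2}d\xi$ and $\mathcal A(v,v')=-\langle Lv,v'\rangle$. Then $\mathcal A(v,v)\ge\min(\mu,\nu)\|\nabla v\|_2^2$.

**Definition.** A *finite-energy weak solution* on $[0,T]$ is a pair with $\rho\geq 0$, $u\in L^2_tH^1$ and $\sqrt\rho\,u\in L^\infty_tL^2$ such that:

- either $\rho$ is bounded, or (P) holds and $\rho\in L^\infty_tL^\gamma$;
- (1) holds in distributions, with initial values $\rho_0$ and $\rho_0u_0$;
- $\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\operatorname{div}u=0$, with initial value $\beta(\rho_0)$, for each $\beta\in C^1[0,\infty)$ that is constant near infinity;
- for almost every $t$,
$$
\int\Big(\tfrac12\rho|u|^2+e(\rho)\Big)(t)+\int_0^t\mathcal A(u,u)\le\int\Big(\tfrac12\rho_0|u_0|^2+e(\rho_0)\Big). \tag{2}
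$$

The third condition is automatic for bounded $\rho$ [DL]. For $P=a\rho^\gamma$ with $\gamma>3/2$, these are the global solutions of Lions [Li] and Feireisl–Novotný–Petzeltová [FNP].

### Previous results

*Critical velocity.* Local well-posedness for large data in critical Besov spaces was developed in [CMZ1, Da2, CMZ2, Da3]. There the density is continuous and bounded away from zero. Discontinuous densities with critical velocity were treated for the incompressible system in [Zh] and for the pressureless system in [WWX].

*Bounded density.* Solutions of (1) were constructed by Hoff [Ho1] for small energy, and by Desjardins [De] and Danchin–Mucha [DM] for $H^1$ velocity. Danchin–Fanelli–Paicu [DFP] allowed slightly subcritical velocity when the density is close to a constant. Uniqueness was proved for linear pressure [Ho2, DM], or under striated regularity of the density [DFP, LZ]. Danchin and Mucha conjectured that their solutions on $\mathbb T^2$ and $\mathbb T^3$ are unique for every strictly increasing convex pressure.

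The best result on this conjecture is due to Pescatore and Violini [PV]. They prove it on $\mathbb T^2$ for $C^1$ pressure. The initial velocity is in $H^1$, and the competing solution must satisfy $\operatorname{div}u\in L^1_tL^\infty$ and the energy equality.

*Weak–strong uniqueness.* The theorems of [Ge, FJN, Fe] require a gradient of the reference density, so they exclude jumps.

### New results

Let $\Delta_k$, $k\ge0$, be the sharp inhomogeneous dyadic Fourier projections. Then $u_0\in B^{1/2}_{2,1}$ means that $b_k=2^{k/2}\|\Delta_ku_0\|_2$ is summable. Define
$$
\omega_k(T)=\min\{1,(4^kT)^{1/4}\},\qquad \Omega(T)=T^{1/4}+\sum_k\omega_k(T)\,b_k .
$$
However large $u_0$ is, $\Omega(T)\to0$ as $T\to0$.

**Theorem 1.** *Let $0\le\rho_0\in L^\infty(\mathbb T^3)$, $\int\rho_0>0$ and $u_0\in B^{1/2}_{2,1}(\mathbb T^3)$. There is $\eta\in(0,1]$, depending only on $\mu,\nu,P,\|\rho_0\|_\infty$ and $\int\rho_0$, such that the following hold whenever $\Omega(T)\le\eta$.*

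*(a) There is a finite-energy weak solution $(r,U)$ on $[0,T]$ with these data and with bounded density. It has the regularity stated in Proposition 4.*

*(b) Every finite-energy weak solution with the same data and bounded density equals $(r,U)$.*

*(c) Under (P), every finite-energy weak solution with the same data equals $(r,U)$.*

In particular, all Lions–Feireisl solutions with such data coincide on $[0,T]$, and their density is bounded there.

**Theorem 2.** *Let $d\in\{2,3\}$ and let $T>0$ be arbitrary. Let $(r,U)$ be a finite-energy weak solution on $[0,T]\times\mathbb T^d$ with positive mass, bounded density, $U\in L^\infty_tH^1$, and equality in (2). Then it is the only finite-energy weak solution with its data and with bounded density. Under (P), it is the only finite-energy weak solution with its data.*

The solutions of [DM] satisfy these hypotheses, so Theorem 2 proves the Danchin–Mucha conjecture in dimension three. In dimension two it removes the divergence bound and the energy equality imposed on the competitor in [PV]. We do not treat the whole space, boundaries, or unbounded competitors with $\gamma\le3/2$.

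### Method and credit

The starting point is the idea of Chen, Miao and Zhang [CMZ1]: parabolic frequency weights make a large critical norm small for short times. Our $\omega_k(T)$ is comparable to their factor $(1-e^{-c4^kT})^{1/r}$ with $r=4$. We apply the weights to the effective velocity [Ho1, Ha], split according to the frequencies of the data as in [Zh]. This makes every coefficient in the uniqueness estimate integrable in time. As in [Da1, CMZ1], densities are compared with the loss of one derivative and one logarithm.

For uniqueness we carry the reference pressure along the competing flow and correct the reference velocity accordingly. A correction of this type appears in [PV]. Here the competitor has no Jacobian bounds and possibly no flow. We therefore use the flow of its mollification and discard each trajectory once its compression deviates from the reference one. The discarded mass is *quadratically* small (Lemmas 5 and 6), which is what closes the estimate. Maximal functions along flows are used as in [CD], and the last step is a version of Yudovich's argument.

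## 2. Tools

Write $\langle f\rangle=\int f$, and let $W^{-1,6}$ be the dual of $W^{1,6/5}$. Set
$$
\mathcal Bf=\nu^{-1}\nabla\Delta^{-1}(f-\langle f\rangle),\qquad 
\mathcal C(v,f)=v\cdot\nabla\mathcal Bf-\mathcal B\operatorname{div}(fv).
$$
Then $L\mathcal Bf=\nabla f$ and $\nu\operatorname{div}\mathcal Bf=f-\langle f\rangle$. The operator $\mathcal B$ gains one derivative in $L^p$ for $1<p<\infty$.

**Lemma 3.** *Let $\|f\|_\infty\le1$, $N\ge1$ and $p<\infty$.*

1. *$\mathcal Bf=w'+w''$, with $\|w'\|_{W^{1,\infty}}\le CN$ and $\|w''\|_\infty\le C2^{-N}$.*
2. *$|\nabla\mathcal Bf|\le C_pN+g$, with $\|g\|_p\le C_p2^{-N}$.*
3. *For $h\in L^6$, $\|\mathcal C(v,h)\|_6\le C\min\{\|v\|_\infty\|h\|_6,\ \|v\|_{W^{1,\infty}}\|h\|_{W^{-1,6}}\}$.*

*Proof.* The $k$-th smooth Littlewood–Paley block of $\mathcal Bf$ is bounded by $C2^{-k}$. Cutting at $k=N$ gives 1. Since $\nabla\mathcal Bf$ is bounded in BMO and has mean zero, the John–Nirenberg inequality gives 2.

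The first bound in 3 is immediate. For the second we use Calderón's commutator theorem [Ta, §3.6]: for a classical pseudodifferential operator $S$ of order one, $\|[v,S]\|_{L^6\to L^6}\le C\|v\|_{W^{1,\infty}}$. Write $h=\langle h\rangle+\operatorname{div}\psi$ with $|\langle h\rangle|+\|\psi\|_6\le C\|h\|_{W^{-1,6}}$. Then
$$
\mathcal C(v,h)=[v^j,\partial_j\partial_k\mathcal B]\psi^k+\partial_j\mathcal B(\psi^k\partial_kv^j)-\langle h\rangle\mathcal B\operatorname{div}v,
$$
and each term has the required bound. ∎

If $\rho\ge0$ is bounded in $L^{3/2}$ and its mass is bounded below, the Poincaré and Hölder inequalities give
$$
\|v\|_{H^1}\le C(\|\sqrt\rho\,v\|_2+\|\nabla v\|_2),\qquad 
\|\rho v\|_{6/5}\le C\|\sqrt\rho\,v\|_2\le C\|v\|_6. \tag{3}
$$
We also use $\|v\|_\infty\le C\|v\|_6^{1/2}\|v\|_{W^{1,6}}^{1/2}$.

Finally, we use the classical local theory [Na, Da2]. If $P$ is smooth on $(0,\infty)$, smooth data with positive density generate a smooth solution on a maximal interval $[0,T^*)$. By the standard $H^s$ energy estimates, it continues as long as $\rho,\rho^{-1}\in L^\infty_{t,x}$, $\nabla\rho\in L^\infty_tL^6$ and $u\in L^2_tW^{2,6}$.

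## 3. Existence

Put $M=2(\|\rho_0\|_\infty+1)$.

**Proposition 4.** *If $\Omega(T)\le\eta$, there is a finite-energy weak solution with $0\le r\le M$ and $U\in L^4(0,T;H^1)$ that has the following properties. Set*
$$
W=\mathcal BP(r),\qquad V=U-W,\qquad \dot U=\partial_tU+U\cdot\nabla U .
$$

*(i) $LV=r\dot U$. For each $s>0$, $U\in L^\infty(s,T;W^{1,6})$ and $\dot U\in L^2(s,T;H^1)$. Moreover $\|U\|_\infty+\|\nabla U\|_3\le Ct^{-1/2}$.*

*(ii) The function*
$$
a(t)=1+\|V\|_{W^{1,\infty}}+\|r\dot U\|_3+t\|r\dot U\|_3^2+\big(\sqrt t\,\|\dot U\|_{H^1}\big)^{4/3}
$$
*is integrable on $(0,T)$. Under (P), so is $\sqrt t\,\|\dot U\|_\infty$, and we then add this term to $a$.*

*(iii) $U$ has a flow of homeomorphisms $Y(t,\cdot)$. The function $J=\exp\int_0^t(\operatorname{div}U)(s,Y)\,ds$ is bounded above and away from zero, and*
$$
\int\varphi(Y)J\,dy=\int\varphi\,dx,\qquad r(t,Y)J=\rho_0 .
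$$

*Proof.* In Steps 1–4, $(\rho,u)$ is a smooth solution with positive density and smooth pressure law. We write $D=\partial_t+u\cdot\nabla$, $W=\mathcal BP(\rho)$, $V=u-W$ and $f=Du$. We work on an interval $[0,T_1)\subset[0,T]$ on which
$$
\rho\le M,\qquad \int_0^{T_1}\|u\|_{H^1}^4\le1. \tag{4}
$$
Constants depend on $P$ only through its Lipschitz norm on $[0,M]$, and in Step 3 also through that of $sP'$. We have
$$
LV=\rho f,\qquad DW=\mathcal C(u,P)+\mathcal B\big((P-\rho P')\operatorname{div}u\big),\qquad \|DW\|_2\le C\|u\|_{H^1}. \tag{5}
$$

**Step 1: the weighted estimate.** Consider the linear parabolic system $\rho Dv-Lv=\rho F$. Test it with $v$ and with $\partial_tv$. Use elliptic regularity and
$$\|u\cdot\nabla v\|_2^2\le C\|u\|_6^2\|\nabla v\|_2\|\nabla^2v\|_2 .$$
By (3), (4) and Gronwall's lemma,
$$
\|v(t)\|_{H^1}^2+\int_s^t\big(\|\sqrt\rho\,Dv\|_2^2+\|\nabla^2v\|_2^2\big)\le C\|v(s)\|_{H^1}^2+C\int_s^t\|F\|_2^2. \tag{6}
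$$
If $F=0$, the energy identity gives $\int_0^t\|v\|_{H^1}^2\le C\|v(0)\|_2^2$. Averaging (6) in $s$, we obtain
$$
\|v(t)\|_{H^1}\le C\min\{\|v(0)\|_{H^1},\ t^{-1/2}\|v(0)\|_2\}.
$$

The field $V$ solves this system with $F=-DW$. Decompose it as $V=v_*+\sum_kv_k$. Here $v_k$ has datum $\Delta_ku_0$ and no force, while $v_*$ has datum $-W(0)$ and force $-DW$. By (4)–(6), $\|v_*\|_{H^1}\le C$. Hence
$$
\|u(t)\|_{H^1}\le Ct^{-1/4}\sigma(t),\qquad 
\sigma(t)=t^{1/4}+\sum_kb_k\min\{(4^kt)^{1/4},(4^kt)^{-1/4}\}. \tag{7}
$$
The function $\sigma$ takes comparable values at comparable times. Summing geometric series gives
$$
\sup_{s\le t}\sigma(s)\le\Omega(t),\qquad \sum_{j\ge0}\sigma(2^{-j}t)\le C\Omega(t). \tag{8}
$$
In particular, $\int_0^{T_1}\|u\|_{H^1}^4\le C\eta^4$.

**Step 2: one material derivative.** Fix $\tau<T_1$ and put $A=\tau^{-1/4}\sigma(\tau)$, so that $1\le A\le\tau^{-1/4}$. By (5)–(7),
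$$
\sup_{[\tau/8,\tau]}\|u\|_{H^1}^2+\int_{\tau/8}^\tau\|\sqrt\rho f\|_2^2\le CA^2 .
$$
Let $(\nabla u)_{ij}=\partial_ju_i$, $\mathbb S(B)=\mu B+(\nu-\mu)(\operatorname{tr}B)I$ and $\Sigma=\mathbb S(\nabla u)-PI$. Following [Ho1], apply $\partial_t+\operatorname{div}(u\,\cdot)$ to $\rho f=\operatorname{div}\Sigma$. This gives
$$
\rho Df=Lf+\operatorname{div}g,\qquad 
g=-\mathbb S(\nabla u\nabla u)+(\rho P'I+\Sigma)\operatorname{div}u-\Sigma\nabla u^{T}. \tag{9}
$$
Put $\ell=1+|\nabla u|$ and $y=1+\|\sqrt\rho f\|_2^2$. Then $|g|\le C\ell^2$, and $\|\ell\|_6\le Cy^{1/2}$ by (5). Testing (9) with $f$ yields
$$
y'+c\|\nabla f\|_2^2\le C\|g\|_2^2\le C\|\ell\|_2\|\ell\|_6^3\le CAy^{3/2}.
$$
Now $\int_{\tau/8}^\tau Ay^{1/2}\le CA^2\tau^{1/2}\le C$, and $y\le CA^2/\tau$ at some time in $[\tau/8,\tau/4]$. Therefore
$$
\sup_{[\tau/4,\tau]}y+\int_{\tau/4}^\tau\|f\|_{H^1}^2\le CA^2/\tau. \tag{10}
$$
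By interpolation, on $[\tau/4,\tau]$,
$$
\|u\|_\infty+\|\ell\|_3\le CA\tau^{-1/4}\le C\tau^{-1/2}. \tag{11}
$$

Both $\|\nabla V\|_\infty$ and $\|\rho f\|_3$ are at most $C\|\rho f\|_2^{1/2}\|f\|_{H^1}^{1/2}$. So (10) and Hölder's inequality give
$$
\int_{\tau/2}^\tau\big(\|V\|_{W^{1,\infty}}^2+\|\rho f\|_3^2\big)\le \frac{C\sigma(\tau)^2}{\tau},\qquad 
\int_{\tau/2}^\tau\big(\sqrt t\|f\|_{H^1}\big)^{4/3}\le C\sigma(\tau)^{4/3}. \tag{12}
$$

**Step 3: two material derivatives, under (P).** Now $|Dg|\le C\ell(|\nabla f|+\ell^2)$. On $[\tau/4,\tau]$ we have $\|g\|_2+\|\sqrt\rho f\|_2\le CA/\tau$. Thus, for a large constant $C_1$,
$$
Z=\tfrac12\mathcal A(f,f)+\int g:\nabla f+C_1A^2\tau^{-2}
$$
is comparable to $\|f\|_{H^1}^2+A^2\tau^{-2}$. Test (9) with $Df$, using $\nabla Df=D\nabla f+\nabla f\nabla u$:
$$
Z'+\|\sqrt\rho\,Df\|_2^2\le C\int\big(\ell|\nabla f|^2+\ell^3|\nabla f|\big)\le C\tau^{-1/2}Z^{1/2}\|\nabla f\|_6+CZ/\tau .
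$$
Here we used (11) and $\|\ell\|_6^3\le CA^3\tau^{-3/2}\le CZ^{1/2}/\tau$.

By (5) and the embedding $W^{1,12/5}\subset L^{12}$,
$$
\|g\|_6\le C\big(1+\|\rho f\|_{12/5}^2\big)\le C\big(1+y^{3/4}Z^{1/4}\big)\le C\tau^{-1/2}Z^{1/2}.
$$
Elliptic regularity in (9) gives $\|\nabla f\|_6\le C\|\sqrt\rho Df\|_2+C\tau^{-1/2}Z^{1/2}$. Consequently
$$Z'+\tfrac12\|\sqrt\rho Df\|_2^2\le CZ/\tau .$$
By (10), $Z\le CA^2\tau^{-2}$ at some time in $[\tau/4,\tau/2]$. Hence
$$
\sup_{[\tau/2,\tau]}\|f\|_{H^1}^2+\int_{\tau/2}^\tau\|f\|_{W^{1,6}}^2\le CA^2\tau^{-2},
$$
and interpolation gives
$$
\int_{\tau/2}^\tau\sqrt t\,\|f\|_\infty\le CA\tau^{1/4}=C\sigma(\tau). \tag{13}
$$

**Step 4: closing the estimates.** Sum (12), and under (P) also (13), over dyadic intervals. By (8), the function $a$ formed from $(\rho,u)$ satisfies
$$
\int_0^ta\le C\Omega(t). \tag{14}
$$
Since $\|\operatorname{div}u\|_\infty\le Ca$, we get $\rho\le\frac M2e^{C\eta}$. For small $\eta$, both bounds in (4) improve strictly. They therefore hold up to $\min(T,T^*)$, and $\rho$ stays bounded away from zero there.

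Suppose that $T^*\le T$. We have
$$
\frac d{dt}\|\nabla\rho\|_6\le C\|\nabla u\|_\infty\|\nabla\rho\|_6+C\|\nabla^2u\|_6,
$$
$$
\|\nabla^2u\|_6\le C(\|f\|_6+\|\nabla\rho\|_6),\qquad 
\|\nabla u\|_\infty\le a+C\log(2+\|\nabla\rho\|_6).
$$
The last inequality follows by splitting $W$ into low and high frequencies. Together with (10) and (14), these bound $\nabla\rho$ in $L^\infty_tL^6$ and $u$ in $L^2_tW^{2,6}$ on $(T^*/2,T^*)$. This contradicts maximality, so $T^*>T$.

**Step 5: rough data.** Let $\rho_0^n$ be a mollification of $\rho_0$ plus $1/n$, and let $u_0^n=\sum_{k\le n}\Delta_ku_0$. Let $P_n(s)=\int P(s\xi)\chi_n(\xi)\,d\xi$, where $\chi_n$ is a smooth approximate identity at $\xi=1$. The preceding bounds hold uniformly for the corresponding solutions $(\rho_n,u_n)$.

Write $\pi_n=\langle P_n(\rho_n)\rangle$. Then:

- $W_n$ is bounded in $L^\infty_tW^{1,6}\cap H^1_tL^2$;
- $\pi_n$ is bounded in $H^1(0,T)$;
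- $V_n$ is bounded in $L^2(s,T;W^{2,6})\cap H^1(s,T;L^2)$ for each $s>0$.

We apply the Aubin–Lions lemma, using (14) near $t=0$. Along a subsequence, $W_n\to W$ and $\pi_n\to\pi$ uniformly, and $V_n\to V$ in $L^1(0,T;C^1)$. Thus $u_n\to U=V+W$ in $L^1_tC^0$, and by (4) also in $L^2_tL^6$.

By Lemma 3, $U$ is log-Lipschitz with a time-integrable constant. By Osgood's lemma it has a flow of homeomorphisms $Y$, and the flows $Y_n$ converge to $Y$ uniformly.

The functions $R_n=\rho_n(t,Y_n)$ solve
$$
\partial_tR_n=-R_n\big[(\operatorname{div}V_n)(t,Y_n)+\nu^{-1}(P_n(R_n)-\pi_n)\big].
$$
By Gronwall's lemma, $R_n\to R$ uniformly in $t$ for almost every label. Hence the Jacobians converge boundedly, $J_n\to J$, and $RJ=\rho_0$. For continuous $\beta$ and $\varphi$,
$$
\int\beta(\rho_n)\varphi\,dx\longrightarrow\int\beta(R)\varphi(Y)J\,dy .
$$
Taking $\beta=1$ gives the change of variables in (iii). Taking $\beta(s)=s$ and $\beta(s)=s^2$ shows that $\rho_n\to r:=R\circ Y^{-1}$ strongly. Thus $W=\mathcal BP(r)$, $\pi=\langle P(r)\rangle$, and (iii) holds.

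These convergences allow passage to the limit in (1) and (2). Also $(\partial_t+u_n\cdot\nabla)u_n\rightharpoonup\dot U$ in $L^2(s,T;H^1)$. Assertions (i) and (ii) follow from (5) and lower semicontinuity. ∎

## 4. Comparing a weak solution with the reference flow

Let $(r,U)$ be given by Proposition 4, and let $(\rho,u)$ be as in Theorem 1(b) or (c). In case (b) put $\gamma=2$. Constants may now depend on both solutions, but not on $t$ or on the parameters $\varepsilon$ and $N$ below.

Let $u_\varepsilon$ be the spatial mollification of $u$, with $\varepsilon\to0$ along a sequence. Let $X$ be its flow and $J_\varepsilon$ the Jacobian of $X$. For a function $f$, define $\tilde f$ by
$$
\tilde f(t,X(t,y))=f(t,Y(t,y)).
$$
We usually suppress the dependence on $\varepsilon$. Set
$$
\Gamma=\operatorname{div}u_\varepsilon-\widetilde{\operatorname{div}U},\qquad 
\lambda(t,y)=\int_0^t\sqrt{J_\varepsilon}\,|\Gamma(s,X)|\,ds .
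$$
Because of the factor $\sqrt{J_\varepsilon}$, Minkowski's inequality gives, without any Jacobian bound,
$$
\|\lambda(t)\|_2\le\int_0^t\|\Gamma\|_2. \tag{15}
$$

The function $h=\sqrt{J_\varepsilon}-\sqrt J$ vanishes initially and satisfies
$$
2\partial_th=\sqrt{J_\varepsilon}\,\Gamma(X)+h\,(\operatorname{div}U)(Y).
$$
Hence $|h|\le C_2\lambda$. Define the decreasing family of *good sets*
$$
G_t=\{y:\lambda(t,y)\le c_0\},\qquad c_0=\inf\sqrt J/(2C_2).
$$
For $y\in G_t$ and $s\le t$,
$$
\tfrac14J(s,y)\le J_\varepsilon(s,y)\le\tfrac94J(s,y),\qquad \int_0^t|(\operatorname{div}u_\varepsilon)(X)|\le C. \tag{16}
$$

We measure the distance between the flows by
$$
\delta(t)=\|\lambda(t)\|_2+\|\zeta(t)\|_6,\qquad \zeta=1_{G_t}\operatorname{dist}(X,Y).
$$
By (15), $\delta$ is bounded uniformly in $t$ and $\varepsilon$. The mass carried by good trajectories has density $\hat\rho$, where
$$
\hat\rho(t,X)=1_{G_t}\,\rho_0/J_\varepsilon\le4M .
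$$

**Lemma 5.** *At each time, with $G=G_t$,*
$$
\int_{G^c}(1+J_\varepsilon)\,dy\le C\delta^2,\qquad \|J_\varepsilon-J\|_{L^2(G)}+\|\hat\rho-\tilde r\|_2\le C\delta, \tag{17}
$$
$$
\|f(X)-f(Y)\|_{L^q(G)}\le C\delta\|\nabla f\|_p\qquad\big(\tfrac65\le p\le3,\ \tfrac1q=\tfrac1p+\tfrac16\big), \tag{18}
$$
$$
\|\tilde f-f\|_{W^{-1,6}}\le C\delta\|f\|_\infty,\qquad \|\tilde f-f\|_2\le C\delta(\|f\|_\infty+\|\nabla f\|_3). \tag{19}
$$

*Proof.* From $|h|\le C_2\lambda$ we get $1+J_\varepsilon\le C\lambda^2$ on $G^c$ and $|J_\varepsilon-J|\le C\lambda$ on $G$. Since $\tilde r(X)=\rho_0/J$, this gives (17).

Outside a null set,
$$|f(x)-f(x')|\le C\operatorname{dist}(x,x')\big(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(x')\big),$$
where $\mathcal M$ is the maximal operator. Hölder's inequality and (16) give (18).

For $\varphi\in W^{1,6/5}\subset L^2$,
$$
\int(\tilde f-f)\varphi\,dx=\int f(Y)\big[\varphi(X)J_\varepsilon-\varphi(Y)J\big]dy .
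$$
On $G$, write the bracket as $(\varphi(X)-\varphi(Y))J_\varepsilon+\varphi(Y)(J_\varepsilon-J)$ and use (17) and (18). On $G^c$, Cauchy–Schwarz and (17) bound each of the two terms by $C\delta\|f\|_\infty\|\varphi\|_2$. This proves the first part of (19).

For the second part, split $\|\tilde f-f\|_2^2=\int|f(Y)-f(X)|^2J_\varepsilon$ over $G$ and $G^c$, and use (18) with $p=3$ and (17). ∎

We do not claim that the density transported by $u_\varepsilon$ converges to $\rho$. The following one-sided statement suffices.

**Lemma 6.** *The uniformly bounded functions $\kappa(t)=\|(\hat\rho-\rho)_+\|_1^{1/6}$ tend to zero for almost every $t$ as $\varepsilon\to0$. Moreover,*
$$
\|\rho-\hat\rho\|_1\le C(\delta+\kappa)^2. \tag{20}
$$

*Proof.* By dominated convergence, the renormalized equation applies to $\theta=\rho/(1+\rho)$. It reads
$$\partial_t\theta+u\cdot\nabla\theta=-\theta(1-\theta)\operatorname{div}u .$$
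The spatial mollification $\theta_\varepsilon\in[0,1]$ then satisfies
$$
\partial_t\theta_\varepsilon+u_\varepsilon\cdot\nabla\theta_\varepsilon=-\theta_\varepsilon(1-\theta_\varepsilon)\operatorname{div}u_\varepsilon+E_\varepsilon,\qquad \|E_\varepsilon\|_{L^1_{t,x}}\to0 .
$$
Indeed, $u\cdot\nabla\theta_\varepsilon-(u\cdot\nabla\theta)_\varepsilon\to0$ in $L^1$ by the commutator lemma of [DL]. The term $(u_\varepsilon-u)\cdot\nabla\theta_\varepsilon$ tends to zero because $\|u_\varepsilon-u\|_{L^2_{t,x}}\le C\varepsilon$ and $\varepsilon\|\nabla\theta_\varepsilon\|_{L^2_{t,x}}\to0$. The source terms converge strongly.

Along $X$, the function $\vartheta=\rho_0/(\rho_0+J_\varepsilon)$ solves the same ordinary differential equation without $E_\varepsilon$. By (16) and Gronwall's lemma,
$$
\int_{G_t}|\theta_\varepsilon(t,X)-\vartheta|\,J_\varepsilon\,dy\le C\|\theta_\varepsilon(0)-\theta(0)\|_1+C\|E_\varepsilon\|_{L^1_{t,x}}\to0 .
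$$
Thus, for almost every $t$, the $L^1(X(t,G_t))$ norm of $\frac{\rho}{1+\rho}-\frac{\hat\rho}{1+\hat\rho}$ tends to zero. Since $\hat\rho\le4M$ and $\hat\rho$ vanishes outside $X(t,G_t)$, we get $\kappa\to0$.

Finally, conservation of mass gives
$$
\|\rho-\hat\rho\|_1=\int(\rho-\hat\rho)+2\kappa^6=\int_{G_t^c}\rho_0+2\kappa^6 ,
$$
and (17) yields (20). ∎

Put $\Pi=P(r)$ and define
$$
\mathcal U=V+\mathcal B\tilde\Pi,\qquad z=u-\mathcal U,\qquad w=\mathcal U-U=\mathcal B(\tilde\Pi-\Pi).
$$
Let $m=1+\|u\|_{H^1}+\|U\|_{H^1}\in L^2(0,T)$. By Proposition 4 and (19),
$$
L\mathcal U=r\dot U+\nabla\tilde\Pi,\qquad \|\operatorname{div}\mathcal U\|_\infty\le Ca,\qquad \|w\|_6\le C\delta,\qquad \|z\|_{H^1}\le Cm. \tag{21}
$$
Moreover,
$$
\Gamma=\operatorname{div}(u_\varepsilon-u)+\operatorname{div}z+\big(\operatorname{div}V-\widetilde{\operatorname{div}V}\big)+\nu^{-1}\langle\Pi-\tilde\Pi\rangle .
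$$
Since $\|\nabla^2V\|_3\le C\|r\dot U\|_3\le Ca$, (19) and (21) give
$$
\|\Gamma\|_2+\|u_\varepsilon-U\|_6\le C\big(\|z\|_{H^1}+a\delta+\|u_\varepsilon-u\|_{H^1}\big). \tag{22}
$$

By Lemma 3, $|U(X)-U(Y)|\le C(a+N)\operatorname{dist}(X,Y)+C2^{-N}$. As the sets $G_t$ decrease,
$$
\zeta(t)\le\int_0^t\Big(1_{G_s}|u_\varepsilon-U|(X)+C(a+N)\zeta+C2^{-N}\Big)ds .
$$
Together with (15), (16) and (22), this gives, for every $N\ge1$,
$$
\delta(t)\le C\int_0^t\Big(\|z\|_{H^1}+(a+N)\delta+2^{-N}+\|u_\varepsilon-u\|_{H^1}\Big)ds. \tag{23}
$$
Taking $N=1$ and applying Gronwall's lemma, we obtain, uniformly in $\varepsilon$,
$$
\delta(t)\le C\sqrt t\,\|m\|_{L^2(0,t)}. \tag{24}
$$

## 5. Proof of Theorem 1(b) and (c)

### 5.1. Splitting the pressure

Choose $K\ge4M+1$ as follows. In case (b), take $K>\sup\rho$. In case (c), take a minimum point of $P$ on $[4M+1,\infty)$. Put
$$
P_\flat(s)=P(\min(s,K)),\qquad P_\sharp=P-P_\flat,\qquad H(s)=s\int_1^sP_\sharp(\xi)\xi^{-2}d\xi .
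$$
The function $P_\flat$ is bounded and Lipschitz, and $P_\sharp=H=0$ on $[0,K]$. In both cases,
$$
H(\rho)\ge0,\qquad 0\le P_\sharp(\rho)\le C\big(H(\rho)+1_{\rho>K}\big). \tag{25}
$$

The function $e_\flat=e-H$ is affine near infinity, and $se_\flat'-e_\flat=P_\flat$. Renormalize with $e_\flat(\cdot+\alpha)$ minus its linear part, and let $\alpha\downarrow0$. This gives
$$\int e_\flat(\rho(t))=\int e_\flat(\rho_0)-\int_0^t\!\!\int P_\flat(\rho)\operatorname{div}u .$$
So (2) becomes
$$
\int\Big(\tfrac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^t\mathcal A(u,u)\le\tfrac12\int\rho_0|u_0|^2+\int_0^t\!\!\int P_\flat(\rho)\operatorname{div}u. \tag{26}
$$
Our relative energy is
$$
\mathcal E=\int\Big(\tfrac12\rho|z|^2+H(\rho)\Big).
$$

### 5.2. The relative energy inequality

Define $\Xi$ by $\Xi(t,Y)J=\partial_t\big(P(\rho_0/J)J\big)$. Then $\|\Xi\|_\infty\le Ca$. Differentiating $\int\Pi\varphi$ and $\int\tilde\Pi\varphi$ in Lagrangian variables gives
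$$
\partial_t\Pi+\operatorname{div}(\Pi U)=\Xi,\qquad 
\partial_t\tilde\Pi+\operatorname{div}(\tilde\Pi u_\varepsilon)=\tilde\Xi+\tilde\Pi\Gamma. \tag{27}
$$
Hence, on $(s,T)$ with $s>0$, and for all $p<\infty$,
$$
\mathcal U\in L^\infty_tW^{1,6},\quad \partial_t\mathcal U\in L^1_tL^6,\quad 
\nabla\mathcal U\in L^1_tL^\infty+L^\infty_tL^p,\quad \operatorname{div}\mathcal U\in L^1_tL^\infty .
$$
On the other hand, $\rho u\in L^\infty_tL^{6/5}$ and $P(\rho)\in L^\infty_tL^1$. Also $\rho u\otimes u\in L^\infty_tL^1\cap L^1_tL^q$, where $1/q=1/\gamma+1/3<1$.

By mollification we may therefore test the momentum equation with $\mathcal U$ and the mass equation with $|\mathcal U|^2/2$. With $D=\partial_t+u\cdot\nabla$, this gives, for almost all $0<s<t$,
$$
\Big[\int\big(\rho u\cdot\mathcal U-\tfrac12\rho|\mathcal U|^2\big)\Big]_s^t
=\int_s^t\Big(\int\big(\rho z\cdot D\mathcal U+P(\rho)\operatorname{div}\mathcal U\big)-\mathcal A(u,\mathcal U)\Big).
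$$
Subtract this from (26) and use the first identity in (21):
$$
\mathcal E(t)+\int_s^t\mathcal A(z,z)\le\iota(s)+\int_s^t(I_1+I_2+I_3), \tag{28}
$$
where
$$
\begin{aligned}
I_1&=\int\Big(\big(P_\flat(\rho)-P_\flat(\tilde r)\big)\operatorname{div}z-P_\sharp(\rho)\operatorname{div}\mathcal U\Big),\\
I_2&=\int(r-\rho)\dot U\cdot z,\qquad\qquad I_3=-\int\rho z\cdot(D\mathcal U-\dot U),\\
\iota(s)&=\tfrac12\int\big(\rho_0|u_0|^2-\rho|u|^2(s)+\rho|z|^2(s)\big)+\int_0^s\!\!\int P_\flat(\rho)\operatorname{div}u .
\end{aligned}
$$

### 5.3. The initial time

Limits $s\to0$ are taken outside a null set. By (18) and (20),
$$
\|\sqrt\rho f\|_2\le\|\sqrt{\hat\rho}f\|_2+C(\delta+\kappa)\|f\|_\infty
\le\|\sqrt rf\|_2+C(\delta+\kappa)(\|f\|_\infty+\|\nabla f\|_3).
$$
Apply this to $f=U-\phi$, where $\phi$ is a fixed smooth field. Proposition 4(i), (21) and (24) give
$$
\limsup_{\varepsilon\to0}\|\sqrt\rho z(s)\|_2\le\|\sqrt\rho(u-\phi)(s)\|_2+\|\sqrt r(U-\phi)(s)\|_2+C_\phi\|m\|_{L^2(0,s)}. \tag{29}
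$$

Both solutions satisfy (26), and their densities and momenta attain the data weakly. So each of the first two terms on the right has upper limit at most $\|\sqrt{\rho_0}(u_0-\phi)\|_2$ as $s\to0$. Also, since $\rho|u|^2\ge2\rho u\cdot\phi-\rho|\phi|^2$,
$$\liminf_{s\to0}\int\rho|u|^2(s)\ge\int\rho_0\big(|u_0|^2-|u_0-\phi|^2\big).$$
Letting $\phi\to u_0$ in $L^2$, we conclude that
$$
\limsup_{s\to0}\ \limsup_{\varepsilon\to0}\ \iota(s)\le0. \tag{30}
$$
By (26), and (29) with $\phi=0$, the function $\limsup_\varepsilon\mathcal E$ is essentially bounded on $(0,T)$.

### 5.4. The three remainders

Write $o_\varepsilon$ for any function of time that tends to zero in $L^1(s,T)$ for every $s>0$. On such intervals $\mathcal E$ is bounded uniformly in $\varepsilon$, because $\mathcal U$ is. Every term below that contains $\kappa$ is $o_\varepsilon$, by Lemma 6, (21) and dominated convergence.

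**The term $I_1$.** Since $P_\flat$ is bounded and Lipschitz, (17) and (20) give
$$
\|P_\flat(\rho)-P_\flat(\tilde r)\|_2\le C\|\rho-\hat\rho\|_1^{1/2}+C\|\hat\rho-\tilde r\|_2\le C(\delta+\kappa).
$$
Also $|\{\rho>K\}|\le\|\rho-\hat\rho\|_1$. By (21) and (25),
$$
|I_1|\le C\delta\|z\|_{H^1}+Ca(\mathcal E+\delta^2)+o_\varepsilon. \tag{31}
$$

**The term $I_2$.** Put $f=\dot U$ and $\mathfrak n=\mathcal E^{1/4}\|z\|_{H^1}^{1/2}$. We have $\hat\rho\le\min(\rho,4M)+(\hat\rho-\rho)_+$. Interpolation between $L^2$ and $L^6$ therefore gives $\|\hat\rho z\|_3\le C\mathfrak n+C\kappa m$. Next,
$$
\int(\hat\rho-r)f\cdot z=\int_{G_t}\rho_0\Big[(f(X)-f(Y))\cdot z(X)+f(Y)\cdot(z(X)-z(Y))\Big]-\int_{G_t^c}\rho_0(f\cdot z)(Y).
$$
By (18) with $p=2$ and by (17), the absolute value of this expression is at most
$$
C\delta\|\nabla f\|_2\|\hat\rho z\|_3+C\delta\|rf\|_3\|z\|_{H^1}.
$$
For the remaining part of $I_2$, (20) gives
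$$
\int|\rho-\hat\rho||f||z|\le C(\delta+\kappa)\big\|\sqrt\rho\,|f||z|\big\|_2+C\kappa\|f\|_6\|z\|_6 .
$$
The norm $\|\sqrt\rho|f||z|\|_2$ is at most $C\|f\|_6\,\mathfrak n$ in case (b), and at most $C\|f\|_\infty\mathcal E^{1/2}$ in case (c). Thus
$$
|I_2|\le C\delta\Big(\|\dot U\|_{H^1}\mathcal E^{1/4}\|z\|_{H^1}^{1/2}+\|r\dot U\|_3\|z\|_{H^1}+\|\dot U\|_\infty\mathcal E^{1/2}\Big)+o_\varepsilon,
$$
where the term with $\|\dot U\|_\infty$ occurs only in case (c). By Young's inequality and the definition of $a$, for every $\alpha>0$,
$$
|I_2|\le\alpha\|z\|_{H^1}^2+C_\alpha a\,(\mathcal E+\delta^2/t)+o_\varepsilon. \tag{32}
$$

**The term $I_3$.** By (27), $D\mathcal U-\dot U=(z+w)\cdot\nabla\mathcal U+F$, where
$$
F=\mathcal C(U,\tilde\Pi-\Pi)-\mathcal B\operatorname{div}\big(\tilde\Pi(u_\varepsilon-U)\big)+\mathcal B(\tilde\Xi-\Xi)+\mathcal B(\tilde\Pi\Gamma).
$$
Apply part 2 of Lemma 3 to $\mathcal B\tilde\Pi$, with $1/p=2/3-1/\gamma>0$. By (3) and (21),
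$$
\int\rho|z||z+w||\nabla\mathcal U|\le C(a+N)(\mathcal E+\delta^2)+C2^{-N}\|\rho\|_\gamma\|z\|_6\|z+w\|_6 .
$$
Now split $W$ as in part 1 of Lemma 3. Part 3 and (19) give
$$
\|\mathcal C(U,\tilde\Pi-\Pi)\|_6\le C(a+N)\delta+C2^{-N}.
$$
The other terms of $F$ are controlled by (19) and (22), so
$$
\|F\|_6\le C\big(\|z\|_{H^1}+(a+N)\delta+2^{-N}+\|u_\varepsilon-u\|_{H^1}\big).
$$
Since $\|\rho z\|_{6/5}\le C\mathcal E^{1/2}$, we obtain
$$
|I_3|\le\alpha\|z\|_{H^1}^2+C_\alpha(a+N)(\mathcal E+\delta^2)+C2^{-N}m^2+o_\varepsilon. \tag{33}
$$

### 5.5. Conclusion

Insert (31)–(33) into (28), use (3), and fix $\alpha$ small. Since $T\le1$, for almost all $0<s<t$,
$$
\mathcal E(t)+c\int_s^t\|z\|_{H^1}^2\le\iota(s)+C\int_s^t(a+N)\Big(\mathcal E+\frac{\delta^2}{\tau}\Big)d\tau+C2^{-N}+\int_s^to_\varepsilon. \tag{34}
$$
Define
$$
\mathcal D(t)=\limsup_{\varepsilon\to0}\Big(\mathcal E(t)+\int_0^t\|z\|_{H^1}^2\Big),\qquad \bar\delta=\limsup_{\varepsilon\to0}\delta,
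$$
$$
Q(t)=\operatorname*{ess\,sup}_{0<\tau\le t}\Big(\mathcal D(\tau)^{1/2}+\frac{\bar\delta(\tau)}{\sqrt\tau}\Big),\qquad S(t)=\int_0^t(a+N)Q .
$$
The function $Q$ is nondecreasing and independent of $N$. It is bounded, by (21), (24) and §5.3.

In (34), let $\varepsilon\to0$ with $s$ fixed, using the reverse Fatou lemma. Then let $s\to0$, using (21) and (30). Pass to the limit in (23) in the same way. For almost every $t$ we get
$$
\mathcal D\le CQS+C2^{-N},\qquad \bar\delta/\sqrt t\le C\big(\mathcal D^{1/2}+S+2^{-N}\big).
$$
Hence $Q\le C(QS)^{1/2}+CS+C2^{-N/2}$. By Young's inequality,
$$
Q(t)\le C_32^{-N/2}+C_3\int_0^t(a+N)Q\qquad\text{for all }N\ge1 .
$$

Suppose that $Q=0$ on $(0,t_0)$, which is vacuously true for $t_0=0$. Gronwall's lemma gives
$$
Q(t)\le C_32^{-N/2}\exp\big(C_3\|a\|_{L^1}+C_3N(t-t_0)\big).
$$
Letting $N\to\infty$ shows that $Q(t)=0$ whenever $t-t_0<\log2/(2C_3)$. After finitely many steps, $Q\equiv0$.

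Therefore $u-U=z+w$ vanishes, by (21). Also
$$\rho-r=(\rho-\hat\rho)+(\hat\rho-\tilde r)+(\tilde r-r)$$
vanishes, by (17), (19) and (20). This proves Theorem 1. ∎

## 6. Proof of Theorem 2

A solution on $\mathbb T^2$ is a solution on $\mathbb T^3$ that is independent of $x_3$ and has zero third velocity component. So we may take $d=3$.

Let $(\rho,u)$ be a competitor. Let $t_*\ge0$ be maximal such that the two solutions agree almost everywhere on $(0,t_*)$, and suppose that $t_*<T$.

As a bounded solution of the continuity equation with velocity in $L^2_tH^1$, $r$ belongs to $C([0,T];L^p)$ for all $p<\infty$ [DL, Li]. Choose times $t_n\to t_*$ at which the energy equality holds and $U(t_n)$ is bounded in $H^1$. Along a subsequence, $U(t_n)\to u_*$ in $L^2$, with $u_*\in H^1\subset B^{1/2}_{2,1}$. The momentum at $t_*$ is then $r(t_*)u_*$, and
$$
\int\Big(\tfrac12r(t_*)|u_*|^2+e(r(t_*))\Big)+\int_0^{t_*}\mathcal A(U,U)=\int\Big(\tfrac12\rho_0|u_0|^2+e(\rho_0)\Big).
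$$

Subtract this identity from (2) for each of the two solutions. They agree before $t_*$, so they have the same dissipation up to $t_*$ and the same weak traces at $t_*$. Hence both are finite-energy weak solutions on $[t_*,T]$ with data $(r(t_*),u_*)$. By Theorem 1 they agree for a further positive time, contradicting the choice of $t_*$. ∎

## References

[CD] G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna–Lions flow, *J. Reine Angew. Math.* 616 (2008).

[CMZ1] Q. Chen, C. Miao, Z. Zhang, On the well-posedness for the viscous shallow water equations, arXiv (2006); *SIAM J. Math. Anal.* 40 (2008).

[CMZ2] Q. Chen, C. Miao, Z. Zhang, Well-posedness in critical spaces for the compressible Navier–Stokes equations with density dependent viscosities, *Rev. Mat. Iberoam.* 26 (2010).

[Da1] R. Danchin, On the uniqueness in critical spaces for compressible Navier–Stokes equations, *NoDEA* 12 (2005).

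[Da2] R. Danchin, Well-posedness in critical spaces for barotropic viscous fluids with truly not constant density, *Comm. PDE* 32 (2007).

[Da3] R. Danchin, A Lagrangian approach for the compressible Navier–Stokes equations, *Ann. Inst. Fourier* 64 (2014).

[De] B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier–Stokes equations, *Comm. PDE* 22 (1997).

[DFP] R. Danchin, F. Fanelli, M. Paicu, A well-posedness result for viscous compressible fluids with only bounded density, *Anal. PDE* 13 (2020).

[DL] R. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

[DM] R. Danchin, P. B. Mucha, Compressible Navier–Stokes equations with ripped density, *Comm. Pure Appl. Math.* 76 (2023); arXiv:1903.09396.

[Fe] E. Feireisl, On weak–strong uniqueness for the compressible Navier–Stokes system with non-monotone pressure law, *Comm. PDE* 44 (2019).

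[FJN] E. Feireisl, B. J. Jin, A. Novotný, Relative entropies, suitable weak solutions, and weak–strong uniqueness for the compressible Navier–Stokes system, *J. Math. Fluid Mech.* 14 (2012).

[FNP] E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).

[Ge] P. Germain, Weak–strong uniqueness for the isentropic compressible Navier–Stokes system, *J. Math. Fluid Mech.* 13 (2011).

[Ha] B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, *Arch. Ration. Mech. Anal.* 202 (2011).

[Ho1] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[Ho2] D. Hoff, Uniqueness of weak solutions of the Navier–Stokes equations of multidimensional, compressible flow, *SIAM J. Math. Anal.* 37 (2006).

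[Li] P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, Vols. 1–2, Oxford, 1996 and 1998.

[LZ] X. Liao, S. M. Zodji, Global-in-time well-posedness of the compressible Navier–Stokes equations with striated density (2025).

[Na] J. Nash, Le problème de Cauchy pour les équations différentielles d'un fluide général, *Bull. Soc. Math. France* 90 (1962).

[PV] L. Pescatore, A. Violini, Uniqueness of solutions to the 2D compressible Navier–Stokes equations for bounded densities, arXiv:2610.18178.

[Ta] M. E. Taylor, *Pseudodifferential Operators and Nonlinear PDE*, Birkhäuser, 1991.

[WWX] X. Wang, J. Wu, F. Xu, Fujita–Kato solution for the 3D compressible pressureless Navier–Stokes equations with discontinuous and large-variation density, arXiv:2508.09764.

[Zh] P. Zhang, Global Fujita–Kato solution of 3-D inhomogeneous incompressible Navier–Stokes system, *Adv. Math.* 363 (2020); arXiv:1806.03612.
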